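\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\PBr}{PBr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PA}{\mathit{PA}}

\begin{document}
\title{Artin groups satisfy the strong Atiyah conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong Atiyah conjecture for all Artin groups, and we show that the group algebra of an Artin group over any field embeds in a division ring. Both results follow from a structure theorem: every Artin group is an extension of a torsion-free elementary amenable group by a locally indicable normal subgroup.
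\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $m_{st}$ denote the order of $st$. Its \emph{Artin group} is
\[
A=\big\langle \sigma_s,\ s\in S \ \big|\ \underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{st}}\ \text{ for } s\ne t,\ m_{st}<\infty\big\rangle .
\]
We write $g\mapsto\bar g$ for the projection $A\to W$. Its kernel $\PA$ is the \emph{pure Artin group}. The group $A$ is \emph{spherical} when $W$ is finite.

Jankiewicz and Schreve \cite{JS} deduced the center conjecture for Artin groups from the $K(\pi,1)$-conjecture, and a proof of the latter has since been given by OpenAI \cite{OpenAI1}. So Artin groups are torsion-free and their centers are known. We turn to their group algebras. For a torsion-free group, the strong Atiyah conjecture makes the following prediction.

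\begin{conj}[The strong Atiyah conjecture for Artin groups]
Let $A$ be an Artin group. For every $m\times n$ matrix over $\C[A]$, the kernel of the associated operator $\ell^2(A)^m\to\ell^2(A)^n$ has integer von Neumann dimension.
\end{conj}

Equivalently, the division closure of $\C[A]$ in the algebra of operators affiliated to the von Neumann algebra of $A$ is a division ring \cite{Linnell}. The statement passes to subgroups. It implies that a free cocompact complex for a subgroup of $A$ has integer $L^2$-Betti numbers.

The conjecture was proved for braid groups by Linnell and Schick \cite{LS}, for right-angled Artin groups by Linnell, Okun and Schick \cite{LOS}, and for virtually compact special groups by Schreve \cite{Schreve}. It holds for locally indicable groups by a theorem of Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JLA}. (A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.) This covers the poly-free Artin groups, but it does not cover the braid group on five strands. A recent preprint \cite{GoG} treats graphs of groups, which is relevant when some $m_{st}$ is infinite. Pure spherical Artin groups are residually torsion-free nilpotent \cite{Marin}, so for spherical $A$ the dimensions above have bounded denominators. Fisher and Ng \cite{FN} obtain the same weak conclusion for mapping class groups. The strong conjecture is not known to pass to finite extensions, and to our knowledge it was open even for the spherical group of type $E_8$.

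\begin{thm}\label{t:main}
Every Artin group satisfies the strong Atiyah conjecture over $\C$.
\end{thm}

We obtain this from a statement about the group itself.

\begin{thm}\label{t:structure}
Every Artin group $A$ has normal subgroups $K\le A_0$ such that
\begin{enumerate}[label=(\alph*)]
\item $A_0$ has finite index and has a finite normal series with residually torsion-free nilpotent quotients, so that $A_0$ and $K$ are locally indicable, and
\item $A/K$ is torsion-free and elementary amenable.
\end{enumerate}
\end{thm}

This also settles Malcev's embedding problem for Artin groups in every characteristic.

\begin{cor}\label{c:division}
For every Artin group $A$ and every field $k$, the algebra $k[A]$ embeds in a division ring.
\end{cor}

The plan of combining a well-behaved subgroup of finite index with a torsion-free amenable quotient is due to Linnell and Schick \cite{LS}. For braid groups both come from the iterated fibrations of configuration spaces, which general Artin groups lack. We use two representations instead. In Section~\ref{s:quantum}, the group $A$ acts on an infinite tensor power of the positive part of a quantum group. The crystal limit shows that this action is faithful, and the classical limit then gives (a). In Section~\ref{s:surface}, we map finite index subgroups of $A$ to surface braid groups. These maps prevent the torsion of $W$ from lifting to the quotient in (b), which we construct in Section~\ref{s:main}.

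Besides classical results, the proof uses two recent theorems. One is the faithfulness of the action of $A$ by spherical twists \cite{OpenAI2}. The other concerns finite quotients of Coxeter groups \cite{HMV}. They are stated below as Theorems~\ref{t:twists} and~\ref{t:coxeter}.

\section{Representations of Artin groups from quantum groups}\label{s:quantum}

We say that $A$ has \emph{symmetric type} if $m_{st}\in\{2,3,\infty\}$ for all $s\neq t$. In that case let $\Gamma$ be the graph with vertex set $I=S\sqcup\{o,o'\}$ in which $s,t\in S$ are joined by $0$, $1$ or $2$ edges according as $m_{st}$ is $2$, $3$ or $\infty$, and each of $o,o'$ is joined by one edge to every other vertex. It defines a symmetric generalized Cartan matrix: $(\alpha_i,\alpha_i)=2$, and $-(\alpha_i,\alpha_j)$ is the number of edges between $i$ and $j$.

Let $Z$ be the zigzag algebra of $\Gamma$ over $\C$, graded by path length. It has a basis consisting of an idempotent $e_i$ and an element of degree two for each vertex $i$, and two opposite arrows for each edge. Put $P_i=Ze_i$, and let $\mathcal K$ be the bounded homotopy category of finitely generated graded projective $Z$-modules. The \emph{spherical twists} $\Theta_s(X)=\operatorname{Cone}(P_s\otimes e_sX\to X)$, for $s\in S$, define an action $g\mapsto\Theta_g$ of $A$ on $\mathcal K$. This action goes back to Khovanov and Seidel \cite{KhS}, and Heng and Licata \cite{HL} extended it to arbitrary labels.

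\begin{thm}[\cite{OpenAI2}]\label{t:twists}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $A$ has symmetric type and $\Theta_g(P_o)\cong P_o$, then $g=1$.
\item Every Artin group embeds in an Artin group of symmetric type.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) is the identity $H(S,1)=A_X$ of \cite{OpenAI2}, with $X=\varnothing$. For arbitrary labels, that paper replaces each $s\in S$ by a finite set $I(s)$ of pairwise non-adjacent vertices. If $m_{st}<\infty$, then $I(s)\cup I(t)$ spans a disjoint union of paths with $m_{st}-1$ vertices each. The resulting graph defines an Artin group $\widetilde A$ of symmetric type, and $\sigma_s\mapsto\prod_{r\in I(s)}\sigma_r$ is a homomorphism $A\to\widetilde A$ \cite{Crisp}, of the kind used in \cite{JS}. The action of $A$ constructed in \cite{OpenAI2} is the composition of this homomorphism with the action of $\widetilde A$ by spherical twists. The same identity shows that this action is faithful, which gives (b).
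\end{proof}

For the rest of this section $A$ has symmetric type. Let $\mathfrak g$ be the Kac--Moody algebra of $\Gamma$ over $\Q$, and let $\mathfrak n$ be its positive nilpotent subalgebra. Let $U$ be the positive part of the quantum group of $\mathfrak g$ over $\Q(v)$, with generators $E_i$, divided powers $E_i^{(a)}$, and Lusztig's bilinear form. Let $T_i=T''_{i,1}$ be Lusztig's automorphism of the full quantum group, and set
\[
U[i]=U\cap T_i^{-1}(U),\qquad U[i]^*=U\cap T_i(U).
\]
We use the following facts.

\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} The subalgebras $U[i]$ and $U[i]^*$ are the orthogonal complements of $E_iU$ and $UE_i$. The isomorphism $T_i\colon U[i]\to U[i]^*$ preserves the form. Each element of $U$ is uniquely $\sum_aE_i^{(a)}x_a$ with $x_a\in U[i]$, and uniquely $\sum_a y_aE_i^{(a)}$ with $y_a\in U[i]^*$ \cite[Ch.~38]{Lusztig}. The form is anisotropic, as the canonical basis is almost orthonormal \cite[14.2.3]{Lusztig}.
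\item\label{U2} The $T_i$ satisfy the braid relations, and $E_j\in U[i]$ for $j\ne i$. If $(\alpha_i,\alpha_j)=0$, then $T_iE_j=E_j$. If $(\alpha_i,\alpha_j)=-1$, then $T_iT_jE_i=E_j$, and the elements $E_i^{(a)}(T_jE_i)^{(b)}E_j^{(c)}$ form a basis of the subalgebra $U_{ij}$ generated by $E_i$ and $E_j$ \cite[Ch.~39, 40]{Lusztig}.
\item\label{U3} Let $\mathcal L\subset U$ be the crystal lattice at $v=\infty$, and let $\mathcal B$ be the crystal basis of $\mathcal L/v^{-1}\mathcal L$. The two decompositions in \ref{U1} restrict to $\mathcal L$. Modulo $v^{-1}$, the lattices $\mathcal L\cap U[i]$ and $\mathcal L\cap U[i]^*$ have bases $\{b:\varepsilon_i(b)=0\}$ and $\{b:\varepsilon_i^*(b)=0\}$. On these bases, left and right multiplication by $E_i^{(a)}$ induce $\tilde f_i^{\,a}$ and $\tilde f_i^{*a}$ respectively \cite{Kashiwara}. The map $T_i$ identifies the two lattices and, up to sign, induces \emph{Saito's reflection} $R_i$ on the bases. Here $R_i(b)$ is the unique element with
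\[
\wt R_i(b)=s_i\wt b,\qquad \tilde e_i^{\max}R_i(b)=\tilde e_i^{*\max}b
\]
\cite{Saito,Lusztig96}.
\item\label{U4} Let $\mathcal O=\Q[v]_{(v-1)}$, and let $U_{\mathcal O}$ be the $\mathcal O$-subalgebra generated by the $E_i$. It is a free $\mathcal O$-module, and it specializes at $v=1$ to the enveloping algebra $U(\mathfrak n)$. The decompositions in \ref{U1} and the isomorphism $T_i$ are defined over $\mathcal O$. Both $U[i]$ and $U[i]^*$ specialize to $U(\mathfrak n_i)$, where $\mathfrak n_i$ is the sum of the positive root spaces other than $\mathfrak g_{\alpha_i}$. The map $T_i$ specializes to the Tits automorphism $n_i$, which sends $\mathfrak g_\alpha$ to $\mathfrak g_{s_i\alpha}$ and whose square is $(-1)^{(\alpha,\alpha_i)}$ on $\mathfrak g_\alpha$ \cite[33.1, 37.1, 38.1]{Lusztig}.
\end{enumerate}

Let $V=\bigotimes_{k\in\Z}U$ be the span of the tensors in which all but finitely many factors equal $1$. By \ref{U1}, there is a linear automorphism $\tau_i$ of $V$ with
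\begin{equation}\label{e:tau}
\tau_i\Big(\bigotimes_k E_i^{(a_k)}x_k\Big)=\bigotimes_k T_i(x_k)\,E_i^{(a_{k-1})}\qquad (x_k\in U[i]).
\end{equation}
Thus $\tau_i$ hands the power of $E_i$ in each factor to the next factor. Up to normalization, these maps are the braid symmetries of the bosonic extension studied by Kashiwara, Kim, Oh and Park \cite{KKOP}. We only need them as linear maps, and we check the relations directly.

\begin{lem}\label{l:braid}
The assignment $\sigma_s\mapsto\tau_s$ defines a representation of $A$ on $V$.
\end{lem}

\begin{proof}
We first observe that
\begin{equation}\label{e:perp}
\text{if $x,u\in U[i]$ and $x\perp uU$, then $T_ix\perp T_i(u)U$.}
\end{equation}
Indeed, $U=T_i(U[i])+UE_i$. The element $T_ix$ is orthogonal to $UE_i$, and for $y\in U[i]$ we have $(T_ix,T_i(u)T_i(y))=(x,uy)=0$.

Let $i,j\in S$ with $m_{ij}\in\{2,3\}$, and put $Y=U[i]\cap U[j]$. This is the orthogonal complement of $E_iU+E_jU$. Hence $U=Y+E_iU+E_jU$, and $U=U_{ij}Y$ by induction on the weight. It is therefore enough to check the relation on tensors $\bigotimes u_kx_k$ with $u_k\in U_{ij}$ and $x_k\in Y$.

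Suppose that $m_{ij}=2$. For $x\in Y$, \eqref{e:perp} with $u=E_j$ gives $T_ix\in U[j]$. So $\tau_j\tau_i$ sends $\bigotimes u_kx_k$ to $\bigotimes T_jT_i(x_k)u_{k-1}$, which is symmetric in $i$ and $j$.

Suppose that $m_{ij}=3$, and let $x\in Y$. By \eqref{e:perp} with $u=T_jE_i$ and with $u=E_j$, the element $T_ix$ is orthogonal to $E_jU$ and to $T_i(E_j)U$. In particular $T_ix\in U[j]$. Applying \eqref{e:perp} for the index $j$ with $u=T_iE_j$ then gives $T_jT_ix\in U[i]$. Now take $u_k=E_i^{(a_k)}(T_jE_i)^{(b_k)}E_j^{(c_k)}$, and apply $\tau_i$, $\tau_j$, $\tau_i$ in turn. The $k$-th factor becomes successively
\begin{align*}
&E_j^{(b_k)}(T_iE_j)^{(c_k)}\,T_i(x_k)\,E_i^{(a_{k-1})},\\
&E_i^{(c_k)}\,T_jT_i(x_k)\,(T_jE_i)^{(a_{k-1})}E_j^{(b_{k-1})},\\
&T_iT_jT_i(x_k)\,E_j^{(a_{k-1})}(T_iE_j)^{(b_{k-1})}E_i^{(c_{k-1})}.
\end{align*}
At each step, the terms to the right of the leading divided power lie in $U[i]$ or $U[j]$ as required, so \eqref{e:tau} applies. The last line is $T_iT_jT_i(x_k)\,\delta(u_{k-1})$, where $\delta$ is the automorphism of $U_{ij}$ exchanging $E_i$ and $E_j$. By linearity this formula holds for arbitrary $u_k\in U_{ij}$, and it is symmetric in $i$ and $j$.
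\end{proof}

Let $\widehat{\mathcal B}$ be the set of sequences $(b_k)_{k\in\Z}$ in $\mathcal B$ with $b_k=1$ for almost all $k$. By \ref{U3}, the automorphism $\tau_s$ preserves the lattice $\bigotimes\mathcal L$. Modulo $v^{-1}$ and up to signs, it induces the permutation of $\widehat{\mathcal B}$ given by
\begin{equation}\label{e:crystal}
\tau_s(b)_k=(\tilde f_s^{*})^{\varepsilon_s(b_{k-1})}R_s(\tilde e_s^{\max}b_k).
\end{equation}
We will show that the same formula describes the action of $\Theta_s$ on the orbit of $P_o$. The underlying relation between reflection functors and Saito's reflections is due to Baumann and Kamnitzer \cite{BK}.

Let $\Pi$ be the preprojective algebra of $\Gamma$. For a finite-dimensional nilpotent $\Pi$-module $M$, let $\soc_iM$ be the largest submodule supported at the vertex $i$. Let $M/\rad_iM$ be the largest such quotient. We call $M$ \emph{generic} if its orbit in Lusztig's nilpotent variety is open. This is the case when $\Ext^1_\Pi(M,M)=0$ \cite{GLS}. Kashiwara and Saito \cite{KS} identify $\mathcal B$ with the set of irreducible components of the nilpotent varieties. So a generic module $M$ has a class $[M]\in\mathcal B$, whose weight is the dimension vector of $M$. By their construction of the crystal operators, the modules $\rad_iM$ and $M/\soc_iM$ are again generic, and
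\begin{equation}\label{e:KS}
\begin{aligned}
\varepsilon_i[M]&=\dim M/\rad_iM, &\qquad \tilde e_i^{\max}[M]&=[\rad_iM],\\
\varepsilon_i^*[M]&=\dim\soc_iM, & \tilde e_i^{*\max}[M]&=[M/\soc_iM].
\end{aligned}
\end{equation}

Next we recall the linear $t$-structure on $\mathcal K$; see for instance \cite{HL}. In a minimal complex $X$, the \emph{level} of an indecomposable projective summand is the sum of its cohomological degree and the internal degree of its generator. The summands of level $k$ form, after a shift, the cohomology object $H^kX$. The heart consists of the complexes of level $0$. Reading off the coefficients of the differential identifies it with the category of finite-dimensional graded $\Pi$-modules, and $P_i$ becomes the simple module at $i$. To obtain the usual signs in $\Pi$, we choose one arrow over each edge and multiply its coefficient in cohomological degree $c$ by $(-1)^c$.

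The grading shift of $\Pi$-modules extends to an autoequivalence $\{1\}$ of $\mathcal K$ that commutes with the twists. It is the level-preserving shift of the two degrees, composed with the automorphism of $Z$ that negates the chosen arrows. We put $\Hom^n(X,Y)=\bigoplus_j\Hom_{\mathcal K}(X,Y\{j\}[n])$ and suppress the shifts $\{j\}$ from the notation. Then $\Hom^n(P_i,P_j)$ is the degree $n$ part of $e_iZe_j$. So for $M,N$ in the heart, $\Hom^n(M,N)$ vanishes unless $0\le n\le2$. For $n=0,1$ it is $\Ext^n_\Pi$ of the underlying ungraded modules. Since $Z$ is a symmetric algebra, $\Hom^2(P_i,M)$ is dual to $\Hom^0(M,P_i)$. Finally $\Theta_sP_s=P_s[-1]$, and there is a triangle
\begin{equation}\label{e:triangle}
\bigoplus_n\Hom^n(P_s,X)\otimes P_s[-n]\longrightarrow X\longrightarrow\Theta_sX .
\end{equation}

\begin{lem}\label{l:layers}
Let $X=\Theta_g(P_o)$ with $g\in A$. Then each $H^kX$ is generic. The sequence $b(X)=([H^kX])_k\in\widehat{\mathcal B}$ satisfies $b(\Theta_sX)=\tau_s\,b(X)$ for all $s\in S$.
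\end{lem}

\begin{proof}
The spectral sequence
\[
E_2^{n,q}=\bigoplus_k\Hom^n(H^kX,H^{k+q}X)\Longrightarrow\Hom^{n+q}(X,X)
\]
is concentrated in the columns $n=0,1,2$, so its middle column survives. Since $\Hom^1(X,X)\cong\Hom^1(P_o,P_o)=0$, we get $\Ext^1_\Pi(H^kX,H^kX)=0$. Thus $H^kX$ is generic.

Fix $k$. Put $M=\rad_sH^kX$ and $a_k=\dim (H^kX/M)$. As $\Gamma$ has no loops, $M$ has no nonzero quotient supported at $s$, and so $\Hom^2(P_s,M)=0$. By \eqref{e:triangle}, the object $M'=\Theta_sM$ lies in the heart, its dimension vector is the reflection by $s$ of that of $M$, and there is an exact sequence
\[
0\to M/\soc_sM\to M'\to\Hom^1(P_s,M)\otimes P_s\to0 .
\]
Hence $\rad_sM'=M/\soc_sM$. Also $\soc_sM'=0$, because $\Hom^0(P_s,M')=\Hom^0(P_s[1],M)=0$.

Applying $\Theta_s$ to $0\to M\to H^kX\to P_s^{a_k}\to0$, we see that $\Theta_s(H^kX)$ has cohomology $M'$ in degree $0$ and $P_s^{a_k}$ in degree $1$, and none in other degrees. This holds for every $k$, so the truncation triangles of $X$ give an exact sequence
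\[
0\to P_s^{a_{k-1}}\to H^k(\Theta_sX)\to M'\to0 .
\]
Its first term is $\soc_sH^k(\Theta_sX)$, since $\soc_sM'=0$. Its middle term is generic, by the first paragraph applied to $\Theta_sX$. By \eqref{e:KS}, the module $M'$ is generic and $[H^k(\Theta_sX)]=(\tilde f_s^*)^{a_{k-1}}[M']$. Moreover $[M]=\tilde e_s^{\max}[H^kX]$ and $\tilde e_s^{\max}[M']=\tilde e_s^{*\max}[M]$, so $[M']=R_s[M]$. This is \eqref{e:crystal}.
\end{proof}

\begin{prop}\label{p:faithful}
The representation of $A$ on $V$ is faithful.
\end{prop}

\begin{proof}
If $g$ acts trivially on $V$, then it acts trivially on $\widehat{\mathcal B}$. By Lemma~\ref{l:layers}, $b(\Theta_gP_o)=b(P_o)$. Comparing weights, we find that the minimal complex of $\Theta_gP_o$ is a single shifted copy of $P_o$. The twists $\Theta_s^{\pm1}$ only add summands $P_s$ with $s\in S$, so this copy is the original, unshifted one. Theorem~\ref{t:twists}(a) gives $g=1$.
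\end{proof}

We now pass to $v=1$. In spherical type, Marin \cite{Marin} used a similar degeneration of the Krammer representation.

\begin{prop}\label{p:pure}
There is a normal series $\PA\ge[\PA,\PA]\ge G_1\ge1$ whose quotients are residually torsion-free nilpotent.
\end{prop}

\begin{proof}
By \ref{U4}, the group $A$ preserves the free $\mathcal O$-module $V_{\mathcal O}=\bigotimes U_{\mathcal O}$. So it acts on
\[
V_1=V_{\mathcal O}/(v-1)V_{\mathcal O}=\bigotimes_kU(\mathfrak n).
\]
The decompositions $U(\mathfrak n)=U(\mathfrak g_{\alpha_s})\otimes U(\mathfrak n_s)=U(\mathfrak n_s)\otimes U(\mathfrak g_{\alpha_s})$ respect the Poincar\'e--Birkhoff--Witt filtration. Hence $A$ preserves the induced filtration $F_0\subset F_1\subset\cdots$ of $V_1$. The associated graded space is $\Sym(\mathfrak n[z^{\pm1}])$, where $\mathfrak nz^k$ comes from the $k$-th factor. By \eqref{e:tau}, the action of $\sigma_s$ on it is induced by the $\Q[z^{\pm1}]$-linear automorphism of $\mathfrak n[z^{\pm1}]$ that is multiplication by $z$ on $\mathfrak g_{\alpha_s}$ and is $n_s$ on $\mathfrak n_s$.

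Thus $A$ permutes the summands $\mathfrak g_\alpha[z^{\pm1}]$, for $\alpha>0$. The element $g\sigma_s^2g^{-1}$ acts on $\mathfrak g_\alpha[z^{\pm1}]$ by $z^2$ if $\alpha=\pm\bar g\alpha_s$, and by $\pm1$ otherwise. These elements generate $\PA$. So $\PA$ acts on each summand by scalars, and $[\PA,\PA]$ acts trivially on each $F_d/F_{d-1}$.

We check the well-known fact that $\PA/[\PA,\PA]$ is free abelian. The class of $g\sigma_s^2g^{-1}$ in this group depends only on $s$ and the coset $\bar g\langle s\rangle$. If $us=tu$ and $\ell(us)>\ell(u)$, then the positive lift of $u\in W$ conjugates $\sigma_s$ to $\sigma_t$. So this class depends only on the reflection $\bar gs\bar g^{-1}$. The exponents of $z$ found above show that the classes of distinct reflections are linearly independent.

Let $G_n$ be the subgroup of $[\PA,\PA]$ acting trivially on $V_{\mathcal O}/(v-1)^nV_{\mathcal O}$. The group $[\PA,\PA]/G_1$ acts faithfully on $V_1=\bigcup F_d$. Its image in $\mathrm{GL}(F_d)$ acts trivially on the quotients of a finite filtration of a $\Q$-vector space, so this image is torsion-free nilpotent. Finally, $[G_m,G_n]\le G_{m+n}$, and $G_n/G_{n+1}$ embeds in the additive group of $\operatorname{End}_\Q(V_1)$ for $n\geq1$. So each $G_1/G_n$ is torsion-free nilpotent, and $\bigcap G_n=1$ by Proposition~\ref{p:faithful}.
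\end{proof}

\section{Representations of Artin groups in surface braid groups}\label{s:surface}

In this section $A$ still has symmetric type. Let $Q=\bigoplus_{s\in S}\Z\alpha_s$ be the root lattice with its $W$-invariant form, and let $\Phi=\bigcup_sW\alpha_s$ be the set of roots. Fix a prime $p$. Let $\Lambda\subset\Z^p$ be the lattice of type $A_{p-1}$, with roots $\rho_{ab}=\epsilon_a-\epsilon_b$ for $a\neq b$, and with its usual action of the symmetric group $\mathfrak S_p$.

\begin{lem}\label{l:cycle}
Let $w\in W$ have order $p$. Then there are an isometric embedding $\psi_0\colon\Lambda\to Q$ taking roots to roots and a $p$-cycle $c\in\mathfrak S_p$ such that $w\psi_0=\psi_0c$.
\end{lem}

\begin{proof}
After conjugating, we may assume that $w$ lies in a finite standard parabolic subgroup $W_T$, which is a simply laced Weyl group. Consider the fixed space of $w$ in the reflection representation of $W_T$. Its pointwise stabilizer is nontrivial and generated by reflections, so some root $\beta$ of $W_T$ is orthogonal to it. If $p=2$, then $w\beta=-\beta$ and we are done.

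Let $p$ be odd. The roots $w^k\beta$ span an irreducible $\Q\langle w\rangle$-module of dimension $p-1$. The roots of $W_T$ in this subspace form a simply laced root system $\Psi$ of rank $p-1$, on which $w$ acts with order $p$. There are fewer than $p$ components, so $w$ preserves each of them, and hence $\Psi$ is irreducible. The order of the automorphism group of $D_{p-1}$ is prime to $p$ for $p\ge5$, and that of $E_6$ is prime to $7$. So $\Psi$ has type $A_{p-1}$. Its automorphism group is $\mathfrak S_p\times\{\pm1\}$, whose elements of order $p$ are the $p$-cycles.
\end{proof}

Let $\Sigma$ be a compact oriented surface with boundary obtained by thickening the complete graph on the vertices $1,\dots,p$. Let $\Br_p(\Sigma)$ be its braid group, based at these vertices. Let $\pi\colon\Br_p(\Sigma)\to\mathfrak S_p$ be the permutation map, with kernel $\PBr_p(\Sigma)$. We write $h_{ab}=h_{ba}$ for the positive half-twist along the edge joining $a$ and $b$. Half-twists along disjoint edges commute, and half-twists along edges with one common endpoint satisfy the braid relation of length three. We need these relations for all pairs of edges at once, which is why $\Sigma$ is not taken to be a disc.

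Fix an integer $N\ge5$. Let $\Omega$ be the finite set of homomorphisms $\psi\colon\Lambda\to Q/NQ$ that preserve the forms modulo $N$. We say that $\psi$ \emph{meets} a root $\beta\in\Phi$ \emph{at} the pair $\{a,b\}$ if $\psi(\rho_{ab})\equiv\pm\beta$. Inner products of roots of $\Lambda$ lie in $[-2,2]$, so they are determined by their residues modulo $N$. Consequently $\psi$ is injective on roots, and the pair $\{a,b\}$ is unique. For $s\in S$ define a permutation of $\Omega\times\Br_p(\Sigma)$ by
\begin{equation}\label{e:frames}
\sigma_s(\psi,x)=\begin{cases}(\psi,\ h_{ab}\,x)&\text{if $\psi$ meets $\alpha_s$ at $\{a,b\}$,}\\ (s\psi,\ x)&\text{if $\psi$ does not meet $\alpha_s$.}\end{cases}
\end{equation}
This construction is modeled on the canonical completion of Haglund and Wise \cite{HW08}, and on the virtual Artin groups of \cite{BPT}.

\begin{lem}\label{l:frames}
Formula \eqref{e:frames} defines an action of $A$. If $g(\psi,x)=(\psi',x')$, then $\psi'\pi(x')=\bar g\,\psi\,\pi(x)$.
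\end{lem}

\begin{proof}
Suppose that $m_{st}=2$. If $\psi$ meets both $\alpha_s$ and $\alpha_t$, it does so at disjoint pairs, and the two half-twists commute. If $\psi$ meets only $\alpha_s$, say at $\{a,b\}$, then the same holds for $t\psi$, and both $\sigma_s\sigma_t$ and $\sigma_t\sigma_s$ send $(\psi,x)$ to $(t\psi,h_{ab}x)$. The case where $\psi$ meets only $\alpha_t$ is symmetric. If $\psi$ meets neither, both products give $(st\psi,x)$.

Suppose that $m_{st}=3$. The group $\langle s,t\rangle$ permutes the roots $\alpha_s$, $\alpha_s+\alpha_t$, $\alpha_t$ up to sign. If $\psi$ meets none of them, then both sides of the braid relation give $(sts\psi,x)$. If $\psi$ meets two of them, then the corresponding roots of $\Lambda$ have inner product $\pm1$, so $\psi$ meets all three. In that case $\sigma_s$ and $\sigma_t$ fix $\psi$ and act by half-twists along edges with one common endpoint, and the relation holds.

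The elements of $\Omega$ meeting exactly one of the three roots come in triples $\psi_1$, $\psi_2=t\psi_1$, $\psi_3=s\psi_2$. These meet $\alpha_s$, $\alpha_s+\alpha_t$, $\alpha_t$ respectively, all at the same pair $\{a,b\}$. The generator $\sigma_s$ exchanges $\psi_2$ and $\psi_3$, and multiplies by $h_{ab}$ over $\psi_1$. The generator $\sigma_t$ exchanges $\psi_1$ and $\psi_2$, and multiplies by $h_{ab}$ over $\psi_3$. So both $\sigma_s\sigma_t\sigma_s$ and $\sigma_t\sigma_s\sigma_t$ send $(\psi_i,x)$ to $(\psi_{4-i},h_{ab}x)$.

It suffices to prove the last assertion for $g=\sigma_s$. It is clear in the second case of \eqref{e:frames}. In the first case it holds because $\psi\circ(a\,b)=s\circ\psi$.
\end{proof}

\begin{prop}\label{p:surface}
Let $w\in W$ have order $p$. There is a finite index normal subgroup $W_w$ of $W$, and a homomorphism
\[
f\colon\{g\in A:\bar g\in W_w\langle w\rangle\}\longrightarrow\Br_p(\Sigma),
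\]
such that $\pi f(g)$ is trivial if $\bar g\in W_w$, and is a $p$-cycle if $\bar g=w$.
\end{prop}

\begin{proof}
The action \eqref{e:frames} covers an action on $\Omega$ in which each $\sigma_s^2$ acts trivially. We denote the resulting action of $W$ on $\Omega$ by $*$. Let $\psi_0$ and $c$ be as in Lemma~\ref{l:cycle}, and let $\psi\in\Omega$ be the reduction of $\psi_0$ modulo $N$. We claim that $w*\psi=\psi$ when $N$ is large.

Write $w=s_r\cdots s_1$. Define $\psi_k\colon\Lambda\to Q$ inductively by $\psi_k=\psi_{k-1}$ if $\alpha_{s_k}$ is the image of a root under $\psi_{k-1}$, and by $\psi_k=s_k\psi_{k-1}$ otherwise. In either case $\psi_k\in s_k\psi_{k-1}\mathfrak S_p$. Since $w\psi_0=\psi_0c$, we get $\psi_r=\psi_0d$ for some $d\in\mathfrak S_p$. A simple reflection $s$ changes the sign of no root other than $\pm\alpha_s$. So the set of roots of $\Lambda$ that $\psi_k$ sends to positive roots does not depend on $k$. This set is a positive system, and $d$ preserves it, so $d=1$. Choose $N\ge5$ dividing none of the nonzero vectors $\psi_{k-1}(\rho_{ab})-\alpha_{s_k}$. Then $\psi_k$ reduces to $(s_k\cdots s_1)*\psi$ for each $k$, which proves the claim.

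Let $W_w$ consist of the elements of $W$ that act trivially on $Q/NQ$ and, through $*$, on $\Omega$. If $\bar g\in W_w\langle w\rangle$, then $\bar g*\psi=\psi$, and we define $f(g)$ by $g(\psi,1)=(\psi,f(g))$. This is a homomorphism, because the action of $A$ commutes with right multiplication by $\Br_p(\Sigma)$. By Lemma~\ref{l:frames} we have $\psi\circ\pi f(g)=\bar g\circ\psi$. As $\psi$ is injective on roots, $\pi f(g)=1$ when $\bar g\in W_w$, and $\pi f(g)=c$ when $\bar g=w$.
\end{proof}

\section{The main theorem}\label{s:main}

We call a homomorphism from $G$ to a finite group \emph{factorizable} if it factors through a torsion-free elementary amenable quotient of $G$. Precomposing a factorizable homomorphism with any homomorphism gives a factorizable one.

Let $\mathcal C$ be the class of all finite groups, or the class of all finite $p$-groups, and let $\widehat H$ denote the pro-$\mathcal C$ completion of a group $H$. Following Serre, $H$ is \emph{$\mathcal C$-good} if $H^*(\widehat H;M)\to H^*(H;M)$ is an isomorphism for every $\widehat H$-module $M$ in $\mathcal C$. We say that $H$ has the \emph{$\mathcal C$-factorization property} if all its homomorphisms to groups in $\mathcal C$ are factorizable. We omit $\mathcal C$ when it is the class of all finite groups. In that case both properties pass to subgroups of finite index.

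The next lemma is the method of Linnell--Schick \cite{LS} and Schreve \cite{Schreve}.

\begin{lem}\label{l:extension}
Let $G$ have finite cohomological dimension, and let $H$ be a normal subgroup with $G/H\in\mathcal C$. If $H$ is $\mathcal C$-good and has the $\mathcal C$-factorization property, then $G\to G/H$ is factorizable.
\end{lem}

\begin{proof}
The group $\widehat H$ is an open normal subgroup of $\widehat G$ with quotient $G/H$. Comparing Hochschild--Serre spectral sequences shows that $G$ is $\mathcal C$-good. So $\widehat G$ has finite cohomological dimension and is torsion-free. Let $e=|G/H|$. Then $x^e\ne1$ for all $x$ in the compact set $\widehat G\setminus\widehat H$. Hence there is an open normal subgroup $J\le\widehat H$ of $\widehat G$ that contains none of these $e$-th powers.

By hypothesis, $H$ has a normal subgroup $K$ that maps into $J$, with $H/K$ torsion-free and elementary amenable. After intersecting its finitely many conjugates, we may assume that $K$ is normal in $G$. Then $G/K$ is elementary amenable. Suppose that $g\in G$ has finite order modulo $K$. Then so does $g^e\in H$, and hence $g^e\in K$. By the choice of $J$ we get $g\in H$, and therefore $g\in K$.
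\end{proof}

We apply this to surface braid groups and to Coxeter groups.

\begin{lem}\label{l:surfacequotient}
Let $C\le\mathfrak S_p$ be generated by a $p$-cycle, and let $\pi^{-1}(C)$ be its preimage in $\Br_p(\Sigma)$. Then $\pi\colon\pi^{-1}(C)\to C$ is factorizable.
\end{lem}

\begin{proof}
The configuration spaces of $\Sigma$ are aspherical manifolds, so $\pi^{-1}(C)$ has finite cohomological dimension. Let $\mathcal C$ be the class of finite $p$-groups. By Lemma~\ref{l:extension}, it suffices to show that each $\PBr_n(\Sigma)$ is $\mathcal C$-good and has the $\mathcal C$-factorization property. We use induction on $n$, starting from the trivial group.

Since $\Sigma$ has boundary, the Fadell--Neuwirth fibration has a section. So $\PBr_n(\Sigma)=L\rtimes H$, where $H=\PBr_{n-1}(\Sigma)$ and $L$ is the finitely generated free fundamental group of $\Sigma$ with $n-1$ punctures. The group $H$ acts trivially on the span of the puncture classes in $H_1(L)$, and on the quotient $H_1(\Sigma)$. It therefore acts unipotently on each lower central quotient $\gamma_jL/\gamma_{j+1}L$.

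It follows that $H$ acts on each characteristic finite $p$-quotient of $L$ through a $p$-group. So the pro-$p$ completion of $L\rtimes H$ is $\widehat L\rtimes\widehat H$. The free group $L$ is $\mathcal C$-good, and so is $H$ by induction. Comparing spectral sequences shows that $L\rtimes H$ is $\mathcal C$-good.

It also follows that $H$ acts on $L/\gamma_jL$ through a torsion-free nilpotent group. A given homomorphism from $L\rtimes H$ to a finite $p$-group kills some $\gamma_jL$. By induction, it also kills a normal subgroup $H'$ of $H$ with $H/H'$ torsion-free and elementary amenable. Intersecting $H'$ with the kernel of the action on $L/\gamma_jL$ preserves these properties. The homomorphism then factors through $(L/\gamma_jL)\rtimes(H/H')$, which is torsion-free and elementary amenable.
\end{proof}

\begin{thm}[\cite{HW10,HMV}]\label{t:coxeter}
Let $W$ be a finitely generated Coxeter group.
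\begin{enumerate}[label=(\alph*)]
\item Some finite index subgroup of $W$ is residually torsion-free nilpotent.
\item The group $W$ is good, and some finite index subgroup of $W$ has the factorization property.
\end{enumerate}
\end{thm}

Part (a) holds because $W$ virtually embeds in a right-angled Artin group \cite{HW10}, and such groups are residually torsion-free nilpotent \cite{DK}. For virtually compact special $W$, part (b) is in \cite{Schreve}. For the general case we refer to the paper of Hughes, M\"oller and Varghese \cite{HMV} and to its appendix, where Fisher and Hughes prove the Atiyah conjecture for Coxeter groups.

\begin{proof}[Proof of Theorem~\ref{t:structure}]
The conclusion passes to subgroups. So by Theorem~\ref{t:twists}(b) we may assume that $A$ has symmetric type. We may also assume that $S\neq\varnothing$.

The group $W$ has finitely many conjugacy classes of elements of prime order. Choose a representative $w$ of each. Let $W_0$ be a finite index normal subgroup of $W$ contained in the corresponding groups $W_w$ from Proposition~\ref{p:surface}, and in the two subgroups from Theorem~\ref{t:coxeter}. In particular $W_0$ is torsion-free. Let $A_0$ be its preimage in $A$. Then $A_0/\PA=W_0$, so (a) follows from Proposition~\ref{p:pure}.

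Let $C$ be a subgroup of $A/A_0=W/W_0$ of prime order $p$. Let $W_C$ and $A_C$ be its preimages in $W$ and $A$. We claim that $A_C\to C$ is factorizable.

Suppose first that $W_C$ is torsion-free. Then it acts freely on the Davis complex, so it has finite cohomological dimension. The group $W_0$ is good and has the factorization property. By Lemma~\ref{l:extension} the map $W_C\to C$ is factorizable, and hence so is $A_C\to C$.

Otherwise $W_C=W_0\langle w\rangle$ with $w$ of order $p$. After conjugating $C$, we may assume that $w$ is one of the chosen representatives. The homomorphism $f$ of Proposition~\ref{p:surface} is then defined on $A_C$. The restriction of $\pi f$ to $A_C$ has kernel $A_0$, and it identifies $C$ with the group generated by a $p$-cycle. The claim now follows from Lemma~\ref{l:surfacequotient}.

So for each $C$ there is a normal subgroup $K_C$ of $A_C$, contained in $A_0$, with $A_C/K_C$ torsion-free and elementary amenable. Each $K_C$ is normalized by $A_0$, so it has finitely many conjugates in $A$. Let $K$ be the intersection of all conjugates of all the $K_C$. Then $A_0/K$ embeds in a finite product of torsion-free elementary amenable groups. Hence $A_0/K$ is torsion-free and $A/K$ is elementary amenable.

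Suppose that $g\in A$ has prime order modulo $K$. Then $g\notin A_0$, so its image generates a subgroup $C\le A/A_0$ of prime order. Now $g\in A_C$ has finite order modulo $K_C$. This forces $g\in K_C\le A_0$, a contradiction. Thus $A/K$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $K$ be as in Theorem~\ref{t:structure}. It is locally indicable, so it satisfies the strong Atiyah conjecture over $\C$ \cite{JLA}. If a torsion-free normal subgroup satisfies the conjecture and the quotient is torsion-free elementary amenable, then the whole group satisfies it \cite{Linnell,LS}. So $A$ does.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:division}]
Residually torsion-free nilpotent groups are bi-orderable, so $K$ has a finite normal series with bi-orderable quotients. By the extension theorem of Hughes \cite{Hughes2}, the algebra $k[K]$ has a Hughes-free division ring of fractions $D$. Such a division ring is unique \cite{Hughes1}, so the conjugation action of $A$ on $k[K]$ extends to $D$. Hence $k[A]=k[K]*(A/K)$ embeds in a crossed product $D*(A/K)$. Since $A/K$ is torsion-free and elementary amenable, this crossed product is an Ore domain \cite{KLM}. Its division ring of fractions contains $k[A]$.
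\end{proof}

\end{document}
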